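\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{propdef}[thm]{Proposition--Definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Moduli and monodromy of families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
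\maketitle

\begin{abstract}
\noindent Let $\mathcal{X}\to B$ be a family of smooth complex curves, of any genus, and let $\g_1,\dots,\g_s$ be the $\Q$--simple ideals of its monodromy Lie algebra. If $r_i$ is the rank of one simple factor of $\g_i\otimes\C$, we prove that the number of moduli of the family is at most
$$3(r_1+\dots+r_s).$$
This bounds the intersection of the Jacobian locus with a Shimura subvariety of $\mathcal{A}_g$, independently of $g$.\\
In particular, Jacobians of dimension $g$ with multiplication by a number field of degree $d$ depend on at most $3g/d$ moduli, and abelian $n$--folds having a power isogenous to a Jacobian on at most $3n$.\\
When the Ceresa cycle is torsion modulo algebraic equivalence, the constant $3$ can be replaced by $2$. Both constants are optimal.
\end{abstract}

\section*{Introduction}

The position of the Jacobian locus with respect to the totally geodesic subvarieties of $\mathcal{A}_g$ has been studied from several sides. Colombo, Pirola and Tortora \cite{CPT} expressed the second fundamental form of the period map as a Hodge--Gaussian map. Their formula led to bounds, linear in $g$, for the dimension of a totally geodesic subvariety generically contained in the Jacobian locus (\cite{CFG}, \cite{FP}). Hain \cite{H3} and de Jong--Zhang \cite{dJZ} excluded many Shimura varieties by topological methods, and a recent preprint of Chen \cite{C} proves the Coleman--Oort conjecture for $g\geq1000$.

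These results concern subvarieties which lie \emph{inside} the Jacobian locus. Much less is known about the dimension of the \emph{intersection} of that locus with a Shimura subvariety, that is, about the number of moduli of a family of curves with small monodromy. Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT} proved that curves whose Jacobians have nontrivial endomorphisms depend on at most $2g-2$ moduli. This bound does not decrease when the endomorphism algebra grows. The examples suggest that it should: the families of \cite{NOPS}, which have multiplication by a field of degree $d$, have $2g/d+1$ moduli.

In this paper we give a bound, valid for every family of curves, in which the genus does not appear. Let $m$ be the number of moduli of the family, and let $\g=\g_1\oplus\dots\oplus\g_s$ be its monodromy Lie algebra, decomposed into $\Q$--simple ideals. The simple factors of $\g_i\otimes\C$ are isomorphic to one another; call $r_i$ their rank. We say that $\g_i$ is of \emph{standard unitary type} if these factors are special linear algebras, and their nontrivial constituents in $H^1$ of the curve are all standard or dual to the standard representation. Set $\rho_i=(r_i+1)/2$ in that case, and $\rho_i=r_i$ otherwise. Our main result (theorem \ref{main}) is the inequality
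$$m\leq3(\rho_1+\dots+\rho_s).$$
For the universal curve it reads $3g-3\leq3g$, so it can be seen as an extension of Riemann's count of moduli. Its point is that each $\g_i$ is counted once, however many simple factors it has over $\C$, and whatever their multiplicities in $H^1$. It has the following consequences.
\begin{enumerate}
\item[(a)] A Shimura subvariety of $\mathcal{A}_g$ whose adjoint group is $\Q$--simple, with complex simple factors of rank $r$, meets the Jacobian locus in dimension at most $3r$.
\item[(b)] Curves of genus $g$ whose Jacobians have multiplication by a number field of degree $d$ depend on at most $3g/d$ moduli.
\item[(c)] Abelian $n$--folds having some power isogenous to a Jacobian depend on at most $3n$ moduli.
\end{enumerate}
For comparison with (c), de Gaay Fortman and Schreieder \cite{dGS} proved that no power of a very general principally polarized abelian variety of dimension $n\geq4$ is isogenous to a Jacobian.

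The idea of the proof is to move the curve so that a few holomorphic forms keep their periods. If the forms are well chosen, each of them imposes about as many conditions as the rank of \emph{one} complex simple factor. On the other hand the resulting leaves are usually transcendental, and the monodromy of their Zariski closures contains a whole $\Q$--simple factor. So a period which is constant along the leaves must be essentially trivial.

We use this remark twice. When three forms keep their periods, so does their harmonic volume. If there are too many moduli, a part of the Ceresa normal function is therefore trivial. This triviality, read on the leaves where two forms keep their periods, forces certain relative periods to be constant, and a second application of the remark gives a contradiction. The local computations involve the function $h$ of the decomposition $\theta\omega=\gamma+\bar\partial h$ in \cite{CPT}. There $\partial h$ defines the Hodge--Gaussian map; here we use the values of $h$ at the zeros of $\omega$.

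Several ingredients come from earlier work. Adjoint forms, and their relation to the Ceresa cycle, are due to Collino and Pirola \cite{CP}. The plan of opposing a vanishing theorem for normal functions to the nontriviality of the Ceresa cycle is that of Pirola \cite{Pi} and Hain \cite{H3}. The computation at the zeros of a form goes back to Griffiths \cite{Gr}. The transcendence argument is Ax's method, in the form given in \cite{BCFN}; an Ax--Schanuel theorem was applied to the Ceresa normal function, for other purposes, in \cite{GZ}.

Our bound says nothing about families with at most three moduli, and in particular about Shimura curves. We also do not expect it to be sharp when $s$ is large (see remark \ref{last}).

Section 1 introduces the isoperiodic foliations and proves the rigidity statement on which the rest depends. In section 2 we apply it to iterated integrals, and obtain what we call null forms. Section 3 shows that a family with a null form has few moduli, and contains the main theorem. Section 4 gives the applications.

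\section{The main construction}

Let $f:\mathcal{X}\to B$ be a smooth projective family of connected curves of genus $g\geq2$, over a smooth irreducible complex variety. Let $m$ be the dimension of the image of $B$ in $\mathcal{M}_g$. We write $X$ for the fiber over a point $b$, and
$$\bH=R^1f_*\Q,\qquad H=H^1(X,\Q),\qquad H_\C=H^{1,0}\oplus H^{0,1},$$
with cup product $\langle\ ,\ \rangle$. The \emph{monodromy group} of a local system will mean the identity component of the Zariski closure of the image of $\pi_1$. Its Lie algebra is the \emph{monodromy algebra}. For $\bH$ they are denoted by $G$ and $\g$.

A dominant base change alters neither $m$ nor the monodromy groups. So we assume that $f$ has a section $p$, and that the Zariski closure of the monodromy of each local system we meet is connected.

A \emph{variation} is an admissible, graded polarizable variation of mixed Hodge structure over $\Q$. All our variations come from geometry. Their vector bundles, connections and Hodge filtrations are algebraic. We recall two classical results (\cite{SZ} 4.19 and \cite{A} theorem 1).

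\begin{thm}\label{classical}
Let $\bL$ be a variation on a smooth irreducible variety $Z$.\\
1. (Fixed part) The space of global flat sections has a mixed Hodge structure, and its restriction to any fiber is a morphism of mixed Hodge structures.\\
2. (Normality) At a very general, i.e.\ Hodge generic, point the monodromy group is a normal subgroup of the Mumford--Tate group. It is semisimple if $\bL$ is pure.
\end{thm}

Let $Y\subseteq Z$ be an irreducible subvariety through a Hodge generic point. Applying normality to a desingularization of $Y$, one sees that \emph{the monodromy algebra of the smooth locus of $Y$ is an ideal in that of $Z$.}

Normality also implies that the $\Q$--simple ideals $\g_1,\dots,\g_s$ of $\g$ define subvariations of $\operatorname{End}\bH$, and that the period map stays locally in an orbit of $G$ (cf.\ \cite{Mo} \S3). Thus, in a flat trivialization around $b$, the Hodge filtration is
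\begin{equation}\label{chart}
F^1_t=\exp(\Xi(t))\,H^{1,0},\qquad\Xi(t)\in\g^{-1,1},\quad\Xi(b)=0,
\end{equation}
with $\Xi$ holomorphic. The differential of $\Xi$ at $b$ is the Higgs field
$$\theta=\theta_1+\dots+\theta_s,\qquad\theta_i:T_bB\to\g_i^{-1,1}.$$
Up to sign, $\theta(\xi):H^{1,0}\to H^{0,1}$ is the cup product with the Kodaira--Spencer class of $\xi$. By Torelli's theorem, $m$ is the generic rank of $\theta$. We denote by $m_i$ the generic rank of $\theta_i$.

For $\omega_1,\dots,\omega_k\in H^{1,0}$, let $c(\omega_1,\dots,\omega_k)$ be the rank of the map
$$\g_\C\to(H_\C/F^1)^k,\qquad\Xi\mapsto(\Xi\omega_1,\dots,\Xi\omega_k).$$
Clearly $c(\omega_1,\dots,\omega_k)\leq\sum c(\omega_j)$.

A closed algebraic subset of the total space of $(F^1)^k$ is \emph{homogeneous} if the maps $\exp(\Xi(t))$ of (\ref{chart}) identify its fibers. Locally over $B$ such a set is a product, so its irreducible components are homogeneous too. Any closed algebraic condition on $(F^1,\omega_1,\dots,\omega_k)$ which is invariant under $G(\C)$ defines a homogeneous set. An example is an upper bound for $c(\omega_1,\dots,\omega_k)$.

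\begin{propdef}[isoperiodic foliations]\label{foliation}
Let $Z$ be a smooth irreducible variety, \'etale over a small enough dense open subset of an irreducible homogeneous set. Let $\omega_1,\dots,\omega_k$ be the tautological sections of $F^1$ on $Z$. Then
$$\cF=\{\zeta\in TZ:\ \nabla_\zeta\omega_1=\dots=\nabla_\zeta\omega_k=0\}$$
is an algebraic foliation, the isoperiodic foliation of $Z$. Moreover:\\
(i) for $z\in Z$ over $b$, every $\xi\in T_bB$ has a lift $\zeta\in T_zZ$ with $\nabla_\zeta\omega_j=\theta(\xi)\omega_j$ for all $j$;\\
(ii) if $c(\omega_1,\dots,\omega_k)<m_i$ on $Z$, then $\theta_i(\cF_z)\neq0$ for general $z$.
\end{propdef}
\begin{proof}
After shrinking $Z$, the distribution $\cF$ has constant rank. Its leaves are locally the fibers of the map $(\omega_1,\dots,\omega_k)$ to $H_\C^k$. The local section $t\mapsto(\exp(\Xi(t))\omega_j)_j$ gives the lift in (i); in particular $Z\to B$ is dominant. By (i), the image of $\cF_z$ in $T_bB$ is the space of those $\xi$ for which all $\theta(\xi)\omega_j$ vanish. Under the hypothesis of (ii) its codimension is less than $m_i$, so it is not contained in $\ker\theta_i$.
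\end{proof}

The next lemma is the case of the Ax--Schanuel theorem that we need. The argument is that of \cite{BCFN}; we include it because it is short.

\begin{lm}\label{ax}
Let $(\mathcal{L},\nabla)$ be an algebraic flat bundle on a smooth irreducible variety $Y$, with complex monodromy algebra $\n$. Let $\cF$ be an algebraic foliation on $Y$ with a Zariski dense leaf, and let $\sigma$ be an algebraic section of $\mathcal{L}$ which is flat along $\cF$. Then, for general $z\in Y$,
$$[\n,\n]\,\sigma(z)\subseteq\{\nabla_\zeta\sigma:\ \zeta\in T_zY\}.$$
\end{lm}
\begin{proof}
Let $P\to Y$ be the bundle of frames $u:\C^n\to\mathcal{L}_z$, with connection form $\alpha$. Thus $\nabla u=u\alpha$ and $d\alpha=-\alpha\wedge\alpha$. Lift a small open piece of the dense leaf horizontally to $P$, and let $U$ be the smooth locus of the Zariski closure of the lift. It dominates $Y$.

The horizontal lift of a vector field in $\cF$ is tangent to $U$, and its flow preserves $\alpha$. Hence the subspace $\alpha(T_uU)\subseteq\mathfrak{gl}_n$ is locally constant along the lifted leaf. Since it depends algebraically on $u$, it is a fixed subspace $\h$ after shrinking $U$. Evaluating $d\alpha=-\alpha\wedge\alpha$ on vector fields of $U$ on which $\alpha$ is constant, we see that $\h$ is a Lie algebra.

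Let $\bar H$ be the smallest algebraic group whose Lie algebra $\bar\h$ contains $\h$. Then $[\bar\h,\bar\h]\subseteq\h$ (\cite{B2} 7.9). The image of $U$ in $P/\bar H$ is horizontal and dominates $Y$, so over a dense open subset of $Y$ it is a finite flat multisection. A subgroup of finite index of the monodromy therefore fixes the point $u\bar H$. It follows that $\n\subseteq u\bar\h u^{-1}$, and $[\n,\n]\subseteq u\h u^{-1}$.

Finally, the function $u^{-1}\sigma$ is constant on the lifted leaf, hence on $U$. Differentiating it gives $\nabla\sigma=(u\alpha u^{-1})\sigma$ on $U$, and the lemma follows.
\end{proof}

Now let $Z\to B$ be dominant, and consider an extension of variations on $Z$
\begin{equation}\label{ext}
0\to\bA\to\bL\to\bD\to0.
\end{equation}
We assume that $\bA$ and $\bD$ are subvariations of tensor powers of $\bH$, up to Tate twists. The monodromy group of $\bH\oplus\bL$ maps onto $G$. The kernel acts trivially on $\bA$ and $\bD$, so it is a vector space
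$$W(\bL)\subseteq\Hom(\bD,\bA).$$
It is a $G$--module, and a subvariation by normality. Fix an integer $e$ with $F^e\bA=0$. Then every section $\beta$ of $F^e\bD$ has a unique lift $\tilde\beta$ to $F^e\bL$.

\begin{prop}\label{rigid}
Write $W=W(\bL)$.\\
(i) If $\beta$ is a local section of $F^e\bD$, and $\nabla_\zeta\beta=0$ for a vector $\zeta\in T_zZ$, then $\nabla_\zeta\tilde\beta\in W_\C\,\beta(z)$.\\
(ii) Let $Z$ be as in \ref{foliation}, with $c(\omega_1,\dots,\omega_k)<m_i$. Let $\beta$ be an algebraic section of $F^e\bD$ such that $\tilde\beta$ is flat along $\cF$. Then $w\beta=0$ for all $w\in\g_iW$.
\end{prop}
\begin{proof}
(i) Let $\bN$ be the variation of those maps $\bD\to\bL$ which induce a scalar on $\bD$. It is an extension of $\Q(0)$ by $\Hom(\bD,\bA)$. An element $w\in W$ moves each splitting of (\ref{ext}) by $w$, so it acts trivially on $\bN/W$. The monodromy of $\bN/W$ thus factors through the reductive group $G$, and $1\in\Q(0)$ lifts to a global flat section.

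By the theorem of the fixed part and strictness, $1$ also lifts to a complex flat section lying everywhere in $F^0(\bN/W)$. Lift the latter, locally, to a holomorphic section $\tau$ of $F^0\bN$. Then $\nabla\tau$ takes values in $W_\C$, and $\tilde\beta=\tau(\beta)$. Hence $\nabla_\zeta\tilde\beta=(\nabla_\zeta\tau)\beta$.

(ii) Let $z_0$ be a point which is Hodge generic for $\bH\oplus\bL$, with $\theta_i(\cF_{z_0})\neq0$. Let $Y$ be the smooth locus of the Zariski closure of its leaf; $\cF$ is tangent to $Y$. The monodromy algebra $\n$ of $\bH\oplus\bL$ on $Y$ is an ideal, defined over $\Q$, in the monodromy algebra on $Z$. Its image in $\g$ is therefore a sum of some of the $\g_j$. Formula (\ref{chart}), applied to $Y$, shows that $\g_i$ is among them, because $\theta_i$ does not vanish on $Y$. It follows that
$$\g_iW\subseteq[\n,W]\subseteq\n,\qquad\g_iW=\g_i(\g_iW)\subseteq[\n,\n].$$

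Apply lemma \ref{ax} to $\sigma=(\omega_1,\dots,\omega_k,\tilde\beta)$. For $w\in\g_iW$ we have $w\sigma=(0,\dots,0,w\beta)$. So at a general point of $Y$ there is a vector $\zeta$ with
$$\nabla_\zeta\omega_1=\dots=\nabla_\zeta\omega_k=0,\qquad\nabla_\zeta\tilde\beta=w\beta.$$
The first equations say that $\zeta\in\cF$, hence $w\beta=0$. By continuity this holds at $z_0$, and the points $z_0$ are dense in $Z$.
\end{proof}

\section{Adjoint forms and iterated integrals}

Let $I$ be the augmentation ideal of $\Q\pi_1(X,p)$, and let $K$ be the kernel of the cup product on $H\otimes H$. The duals of the spaces $I/I^3$ form a variation $\bE$ on $B$, which is an extension
$$0\to\bH\to\bE\to\bK\to0$$
(\cite{H1}, \cite{H2}). We have $F^2H=0$ and $F^2K=H^{1,0}\otimes H^{1,0}$. The lift of $\omega_1\otimes\omega_2$ to $F^2\bE$ is the iterated integral $\gamma\mapsto\int_\gamma\omega_1\omega_2$. From now on
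$$W=W(\bE)\subseteq\Hom(K,H).$$

Let $\xi\in T_bB$ and $\omega\in H^{1,0}$ satisfy $\theta(\xi)\omega=0$. Restrict the family to a disc with coordinate $t$, such that $\partial/\partial t=\xi$ at $t=0$. We can extend $\omega$ to a holomorphic section $\omega(t)$ of $F^1$ with $\nabla_\xi\omega=0$. The abelian integral $z_\omega=\int_p\omega(t)$ is a multivalued holomorphic function on the total space. Its branches differ by periods, whose derivatives vanish at $t=0$. So, for a local lift $v$ of $\partial/\partial t$, the function
$$h_\omega=v(z_\omega)|_{t=0}$$
does not depend on the branch. Adding a vertical field $v'$ to $v$ adds $\omega(v')$ to $h_\omega$.

\begin{propdef}[adjoint forms, cf.\ \cite{CP}]\label{adjoint}
Assume that $\theta(\xi)\omega_1=\theta(\xi)\omega_2=0$. Then
$$\psi_\xi(\omega_1,\omega_2)=h_{\omega_1}\omega_2-h_{\omega_2}\omega_1$$
is a holomorphic form on $X$, the adjoint form. It is equal to $\nabla_\xi\int\omega_1\omega_2$, and it lies in $W_\C(\omega_1\otimes\omega_2)$.
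\end{propdef}
\begin{proof}
The expression does not depend on $v$, so it is globally defined. Write $z_j=z_{\omega_j}$. Let $\gamma_t$ be a smooth family of loops in the fibers, based on the section $p$, and let $v$ be its velocity. We have $\int_{\gamma_t}\omega_1\omega_2=\int_{\gamma_t}z_1\,dz_2$. By Cartan's formula, the derivative at $t=0$ is
$$\int_{\gamma_0}\iota_v(dz_1\wedge dz_2)+\Big[z_1\,v(z_2)\Big]_{\partial\gamma_0}.$$
At the two ends of $\gamma_t$ the function $z_2$ is equal to $0$ and to a period of $\omega_2(t)$. So $v(z_2)$ vanishes there, and the derivative is $\int_{\gamma_0}\psi_\xi(\omega_1,\omega_2)$. The last assertion now follows from \ref{rigid}(i).
\end{proof}

For $w\in W_\C$, write
$$T_w(v_1,v_2,v_3)=\langle w(v_1\otimes v_2),v_3\rangle\qquad\text{whenever }\langle v_1,v_2\rangle=0.$$

\begin{prop}\label{three}
If $\omega_1,\omega_2,\omega_3\in H^{1,0}$ satisfy $c(\omega_1,\omega_2,\omega_3)<m_i$, then $T_w(\omega_1,\omega_2,\omega_3)=0$ for all $w\in\g_iW_\C$.
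\end{prop}
\begin{proof}
Such triples form a homogeneous set. By continuity, it is enough to work on a dense open subset $Z$ of one of its components. Push out $\bE\otimes\bH$ along the cup product $\bH\otimes\bH\to\Q(-1)$. We obtain an extension
$$0\to\Q(-1)\to\bL\to\bK\otimes\bH\to0,$$
and $W(\bL)$ consists of the forms $T_w$, $w\in W$. The lift to $F^3\bL$ of $\beta=\omega_1\otimes\omega_2\otimes\omega_3$ is the class of $(\int\omega_1\omega_2)\otimes\omega_3$. For $\zeta\in\cF$,
$$\nabla_\zeta\tilde\beta=\langle\psi_\zeta(\omega_1,\omega_2),\omega_3\rangle=0,$$
because both forms are holomorphic. Now apply \ref{rigid}(ii).
\end{proof}

\begin{dfn}
A form $y\in H^{1,0}$ is null if $T_w(y,\omega_2,\omega_3)=0$ for all $w\in W_\C$ and all $\omega_2,\omega_3\in H^{1,0}$. Equivalently, $W_\C(y\otimes H^{1,0})\subseteq H^{1,0}$.
\end{dfn}

To produce null forms we need to know the numbers $c(\omega)$.

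\medskip
\noindent\emph{The pieces of $H^1$}
\medskip

The Hodge grading of $\g_\C$ is given by an element $\sum\mu_\s$, where $\s$ runs over the simple factors and $\mu_\s\in\s$. The factor $\s$ is \emph{noncompact} if $\mu_\s\neq0$. Under the sum of the noncompact factors, $H_\C$ is a direct sum of irreducible submodules $V=V^{1,0}\oplus V^{0,1}$ compatible with the Hodge decomposition. We call them \emph{pieces}.

Since there are only two Hodge types, at most one noncompact factor $\s$ acts nontrivially on a piece $V$. If there is one, we say that $V$ \emph{belongs} to $\s$. In that case $\mu_\s$, being traceless, acts by a positive scalar on $V^{1,0}$ and by a negative one on $V^{0,1}$. The conjugate piece $\bar V$ is dual to $V$.

The space $V^{1,0}$ is irreducible under the centralizer of $\mu_\s$. It is therefore spanned by the translates of a highest weight vector under that centralizer. We call these vectors \emph{extremal}, and write $c(V)$ for the value of $c$ on them. In a trivial piece all vectors count as extremal, and $c(V)=0$.

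The nontrivial pieces were classified by Satake (\cite{Sa}; see also \cite{D} 1.3.9). They are listed below, with the value of $c(V)=\dim\s^{-1,1}v$ for an extremal vector $v$.
\begin{center}
\begin{tabular}{l|l|l}
$\s$ & $V$ & $c(V)$\\ \hline
$\mathfrak{sp}_{2n}$ & standard & $n$\\
$\mathfrak{so}_{2n}$, $n\geq5$ & standard & $n-1$\\
$\mathfrak{so}_{2n+1}$, $n\geq3$ & spin & $n$\\
$\mathfrak{so}_{2n}$, $n\geq4$ & half--spin & $n-1$\\
$\mathfrak{sl}_{p+q}$ & standard or dual, of signature $(p,q)$ & $q$\\
$\mathfrak{sl}_{n+1}$ & another exterior power & $\leq n$
\end{tabular}
\end{center}
In the spin cases $\mu_\s$ is the first fundamental coweight. The last row occurs only when $\dim\s^{-1,1}=n$.

Let $\rho_j$ be as in the introduction, and set $\rho=\max_j\rho_j\geq1$. For a piece $V$ belonging to a factor of $\g_j$, the table gives
\begin{equation}\label{costs}
c(V)+c(\bar V)\leq2\rho_j,\qquad c(V)\leq2\rho_j-1.
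\end{equation}
It also gives $c(V)\leq\rho_j$, unless $\g_j$ is of standard unitary type.

\begin{thm}\label{vanishing}
Assume $m_i>3\rho$. Let $V_1$ be a piece belonging to a factor of $\g_i$, with $c(V_1)\leq\rho_i$. Then every form in $V_1^{1,0}$ is null.
\end{thm}
\begin{proof}
Let $V_2,V_3$ be any pieces, and let $v_j\in V_j^{1,0}$ be extremal, $j=1,2,3$. We must show that $T_w(v_1,v_2,v_3)=0$. The module $W_\C$ is the sum of $\g_iW_\C$ and of its $\g_i$--invariants.

(i) \emph{Invariant elements.} Let $\s$ be the factor to which $V_1$ belongs. The eigenvalue of $\mu_\s$ is positive on $v_1$ and nonnegative on $v_2$ and $v_3$. So a $\g_i$--invariant form $T_w$ vanishes on $v_1\otimes v_2\otimes v_3$.

From now on $w\in\g_iW_\C$. If $c(v_1,v_2,v_3)\leq3\rho$, we conclude by proposition \ref{three}. This is always so when no $\g_j$ is of standard unitary type. Assume then that $c(v_1,v_2,v_3)>3\rho$, so that $\sum c(V_j)>3\rho$.

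(ii) \emph{Passing to the conjugate triple.} By (\ref{costs}) the three pieces are nontrivial, and $\sum c(\bar V_j)<3\rho$. Apply proposition \ref{three} to the extremal vectors of the $\bar V_j$, and take complex conjugates. We find that every $T_w$, $w\in\g_iW_\C$, vanishes on $V_1^{0,1}\times V_2^{0,1}\times V_3^{0,1}$. As $\g_iW_\C$ is stable under $G$, it is enough to find an element of $G(\C)$ which moves each $v_j$ into $V_j^{0,1}$.

(iii) \emph{Moving the vectors.} One of $c(V_2),c(V_3)$ exceeds $\rho$; say it is $c(V_3)$, the other case being identical. Then $V_3$ belongs to a factor of standard unitary type. We treat one noncompact factor $\s$ at a time. If only one $V_j$ belongs to $\s$, we move its extremal vector to a lowest weight vector.

Suppose that $\s=\mathfrak{sl}(V)$ is of standard unitary type, with $V$ of signature $(p,q)$. The $v_j$ concerned are $k$ vectors in $V^{1,0}$ and $l$ linear forms vanishing on $V^{1,0}$. If $k\leq q$ and $l\leq p$, some $q$--dimensional subspace of $V$ contains the vectors and is annihilated by the forms. We move that subspace to $V^{0,1}$. Otherwise, replacing $V$ by its dual if necessary, we have $k>q$. Now $k=3$ is impossible, because $c(V_1)\neq c(V_3)$. And $k=2$ gives $q=1$, whence $\sum c(V_j)\leq2+(2\rho-1)\leq3\rho$, against our assumption.

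It remains to consider the case where $V_1$ and $V_2$ belong to a factor $\s$ of another type. If $\s=\mathfrak{sl}_{n+1}$, then by Galois conjugation it has a piece as in the last row of the table. So $c(v_1,v_2)\leq\dim\s^{-1,1}=n\leq\rho$, and $c(v_1,v_2,v_3)<3\rho$, again against our assumption. In the symplectic and spin cases an element of the Weyl group takes $\mu_\s$ to $-\mu_\s$, and so exchanges the two Hodge types. For the standard representation of $\mathfrak{so}_{2n}$, the vectors $v_1,v_2$ span an isotropic subspace of dimension at most two, and Witt's theorem moves it into $V^{0,1}$.
\end{proof}

\section{Null forms and the number of moduli}

On a family of hyperelliptic curves, with $p$ a Weierstrass section, $W$ vanishes and all forms are null. In this section we show that a single null form already imposes a bound of hyperelliptic size.

\begin{thm}\label{null}
Assume that on some fiber there is a nonzero null form $y\in\g_iH_\C$ with $c(y)\leq\rho_i$. Then $m_i\leq2\rho_i$.
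\end{thm}

The plan is as follows. We fix the periods of $y$ and of a second form $x$. Since $y$ is null, the forms whose periods then stay fixed are stable under taking adjoints with $y$. This splits $x$, on the divisor of $y$, into parts supported on groups of zeros whose relative periods are constant. By proposition \ref{rigid}, these relative periods stay constant as soon as the periods of $y$ do. It follows that fixing the periods of $y$ fixes those of $x$, which is too much.

\begin{proof}
Suppose that $m_i>2\rho_i$. The null forms $y\in\g_iH_\C$ with $c(y)\leq\rho_i$ make up a homogeneous set. Let $\Sigma$ be a component of it which contains a nonzero form. Let $\Sigma'$ be the homogeneous set of all $x\in H^{1,0}$ with $c(x)\leq\rho_i$.

\medskip
\noindent\emph{Claim.} At a general point $(y,x)$ of any component of $\Sigma\times_B\Sigma'$, the equation $\theta(\xi)y=0$ implies $\theta(\xi)x=0$.
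\medskip

Choose $Z$ \'etale over a dense open subset of the component, as in \ref{foliation}. We may assume that the divisor of $y$ is $R=\sum k_aP_a$, for disjoint sections $P_a$ and constant multiplicities $k_a$. Let $\cF$ be the isoperiodic foliation of the pair $(y,x)$. Note that $c(y,x)\leq2\rho_i<m_i$.

For a vector $\zeta\in T_zZ$ with $\nabla_\zeta y=0$, define
$$\lambda_a(\zeta)=\zeta\Big(\int_p^{P_a}y\Big).$$
This does not depend on the path. Let $\lambda(\zeta)$ be the function on the scheme $R$ which is equal to the constant $\lambda_a(\zeta)$ on $k_aP_a$.

Over a disc tangent to $\zeta$ there are coordinates $(t,u)$ around $P_a$ in which
\begin{equation}\label{normal}
z_y=\int_p^{P_a}y+u^{k_a+1}.
\end{equation}
For the lift $v_a=\partial/\partial t$ given by these coordinates, $h_y$ is the constant $\lambda_a(\zeta)$. Therefore, whenever $\theta(\zeta)\omega=0$,
\begin{equation}\label{restriction}
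\psi_\zeta(y,\omega)|_R=\lambda(\zeta)\,\omega|_R.
\end{equation}

Write $a\sim a'$ if $\lambda_a=\lambda_{a'}$ identically on $\cF$. Fix a general point $z\in Z$, so that inequivalent indices give different linear forms on $\cF_z$.

\medskip
\noindent\emph{Step 1.} For each equivalence class $C$ there is a holomorphic form $x_C$ on $X$ which agrees with $x$ on $k_aP_a$ for $a\in C$, and vanishes on $k_aP_a$ for $a\notin C$.

Set
$$M=\{\omega\in H^{1,0}:\ \theta(\zeta)\omega=0\text{ for all }\zeta\in\cF_z\}.$$
This space contains $y$ and $x$. Take $\omega\in M$ and $\zeta\in\cF_z$. By \ref{adjoint}, the form $\psi=\psi_\zeta(y,\omega)$ is equal to $w(y\otimes\omega)$ for some $w\in W_\C$. Any $\Xi\in\theta(\cF_z)\subseteq\g^{-1,1}$ annihilates both $y$ and $\omega$, so
$$\Xi\psi=(\Xi w)(y\otimes\omega).$$
The left hand side lies in $H^{0,1}$. The right hand side lies in $H^{1,0}$, since $\Xi w\in W_\C$ and $y$ is null. Hence $\Xi\psi=0$, that is, $\psi\in M$.

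By (\ref{restriction}), the space $M|_R$ is thus stable under multiplication by $\lambda(\zeta)$, for all $\zeta\in\cF_z$. For a general such $\zeta$, the characteristic function of $C$ is a polynomial in $\lambda(\zeta)$. Multiplying $x|_R$ by it, we obtain $x_C$.

\medskip
\noindent\emph{Step 2.} If $a\sim a'$, then $\lambda_a(\zeta)=\lambda_{a'}(\zeta)$ for \emph{every} $\zeta$ with $\nabla_\zeta y=0$.

For $a\neq a'$, the groups $H^1(X,\{P_a,P_{a'}\})$ form an extension
$$0\to\Q(0)\to\bL\to\bH\to0$$
on $Z$. The lift $\tilde y\in F^1\bL$ is the relative class of the form $y$. If $\nabla_\zeta y=0$, then $\nabla_\zeta\tilde y=\pm(\lambda_a(\zeta)-\lambda_{a'}(\zeta))$. So $\tilde y$ is flat along $\cF$, and by \ref{rigid}(ii) the space $\g_iW(\bL)$ annihilates $y$. The $\g_i$--invariant elements of $W(\bL)\subseteq H^*$ also annihilate $y$, because $y\in\g_iH_\C$. Thus $W(\bL)y=0$, and step 2 follows from \ref{rigid}(i).

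\medskip
\noindent\emph{Step 3.} Proof of the claim.

Let $\theta(\xi)y=0$. By \ref{foliation}(i), $\xi$ has a lift $\zeta$ with $\nabla_\zeta y=0$. Along $X-R$ there is a unique lift $v_0$ of $\partial/\partial t$ with $v_0(z_y)=0$. By (\ref{normal}), $v_a-v_0$ is the vertical field $\lambda_a(\zeta)/y$. These differences are a \v Cech cocycle for the Kodaira--Spencer class of $\xi$. Hence, up to sign, $\theta(\xi)x\in H^1(\mathcal{O}_X)$ is the coboundary of $\lambda(\zeta)x|_R$ in the sequence
$$0\to\mathcal{O}_X\stackrel{y}{\longrightarrow}\Omega^1_X\to\Omega^1_X|_R\to0.$$
By step 2, $\lambda(\zeta)$ has a constant value $\lambda_C$ on each class $C$. By step 1, $\lambda(\zeta)x|_R$ is then the restriction of the holomorphic form $\sum_C\lambda_Cx_C$. Its coboundary vanishes, and the claim is proved.

\medskip
The spaces $\{\xi:\theta(\xi)y=0\}$ form a vector bundle over a dense open subset of $\Sigma$. Each component of $\Sigma\times_B\Sigma'$ dominates $\Sigma$, because both sets are locally products over $B$. So, by continuity, for a general $y\in\Sigma$ the claim holds for all $x$ with $c(x)\leq\rho_i$.

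Fix such a $y$, and let $\theta(\xi)y=0$. By (\ref{costs}), every noncompact factor $\s$ of $\g_i$ has a piece $V$ with $c(V)\leq\rho_i$. The operator $\theta(\xi)$ annihilates the extremal vectors of $V$, hence all of $V$. Since $\s$ acts faithfully on $V$, the component of $\theta(\xi)$ in $\s$ is zero. Thus $\theta_i$ vanishes on a subspace of $T_bB$ of codimension at most $c(y)$. As $b$ is general, this gives $m_i\leq\rho_i$, a contradiction.
\end{proof}

\begin{thm}\label{main}
For every family of smooth curves of genus $g\geq2$,
$$m_i\leq3\max_j\rho_j\quad\text{for all }i,\qquad\text{and}\qquad m\leq3(\rho_1+\dots+\rho_s).$$
\end{thm}
\begin{proof}
Suppose that $m_i>3\rho$. Then $\g_i$ has a noncompact factor, and by (\ref{costs}) this factor has a piece $V$ with $c(V)\leq\rho_i$. An extremal vector of $V$ is null by theorem \ref{vanishing}. Theorem \ref{null} then gives $m_i\leq2\rho_i$, which is absurd. This proves the first inequality.

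We prove the second by induction on $s$. If $s=0$, then $\theta=0$ and $m=0$. Otherwise choose $i$ with $\rho_i=\rho$. After a finite base change, the period map of the variation $\g_i$ goes to a torsion free arithmetic quotient of a bounded symmetric domain, and it is algebraic by \cite{B1}.

Let $B'$ be the smooth locus of a component of a very general fiber of this map. Its tangent space at a general point is $\ker\theta_i$, so the family over $B'$ has $m-m_i$ moduli. Its monodromy algebra is an ideal of $\g$. This ideal does not contain $\g_i$, since the polarized Hodge structure $\g_i$ is locally constant on $B'$ and so has finite monodromy there. By induction, $m-m_i\leq3\sum_{j\neq i}\rho_j$, while $m_i\leq3\rho_i$.
\end{proof}

\section{Applications}

\noindent\emph{Shimura subvarieties}

\begin{cor}\label{shimura}
Let $S\subseteq\mathcal{A}_g$ be a special subvariety. Assume that the adjoint of its generic Mumford--Tate group is $\Q$--simple, with complex simple factors of rank $r$. Then the Jacobians of smooth curves in $S$ form a locus of dimension at most $3r$.
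\end{cor}
\begin{proof}
The Lie algebra of the derived Mumford--Tate group is an absolutely simple Lie algebra $\mathfrak{m}$ of rank $r$ over a number field $F$, regarded as a Lie algebra over $\Q$. For a family of curves with Jacobians in $S$ we have $\g\subseteq\mathfrak{m}$. Choose an embedding of $F$ in $\C$. The map $\g\otimes_\Q\C\to\mathfrak{m}\otimes_F\C$ is injective on $\g$, so it is injective on at least one simple factor of each $\g_i$. Hence $\sum\rho_i\leq\sum r_i\leq r$.
\end{proof}

For fixed $r$, both $g$ and $\dim S$ can be arbitrarily large.

\medskip
\noindent\emph{Endomorphisms and powers}

\begin{lm}\label{count}
Let $U\subseteq H_\C$ be a $\g_\C$--submodule. Assume that every irreducible constituent of $H_\C$ is isomorphic to a conjugate, under $\operatorname{Aut}(\C)$, of a constituent of $U$. Then $2(\rho_1+\dots+\rho_s)\leq\dim U$.
\end{lm}
\begin{proof}
A nontrivial irreducible representation of a simple Lie algebra of rank $r$ has dimension at least $2r$, except for the standard representation of $\mathfrak{sl}_{r+1}$ and its dual. So each $\g_i$ has a simple factor $\s_i$ with an irreducible constituent in $H_\C$ of dimension at least $2\rho_i$. After conjugating $\s_i$, we may assume that this constituent occurs in $U$. The irreducible summands of $U$ under $\bigoplus\s_i$ are tensor products, and a product of integers $\geq2$ is at least their sum.
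\end{proof}

\begin{cor}\label{field}
If the Jacobians of a family of curves of genus $g$ have multiplication by a number field of degree $d$, then $m\leq3g/d$.
\end{cor}
\begin{proof}
After a base change the field acts on $\bH$. Its eigenspaces in $H_\C$ have dimension $2g/d$, and $\operatorname{Aut}(\C)$ permutes them transitively. Take one of them as $U$ in lemma \ref{count}.
\end{proof}

\begin{cor}\label{power}
Consider a family of polarized abelian $n$--folds whose very general member has a power isogenous to a Jacobian. Then the family has at most $3n$ moduli.
\end{cor}
\begin{proof}
We may assume that $n\geq2$. There are only countably many algebraic families of such isogenies. So, after a dominant base change, there is a family of curves with $\bH\simeq\mathbb{U}^{\oplus k}$, where $\mathbb{U}$ is the variation of rank $2n$ of the abelian varieties. The two Higgs fields have the same kernel, so the two families have the same number of moduli. Take a fiber of $\mathbb{U}_\C$ as $U$ in lemma \ref{count}.
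\end{proof}

\noindent\emph{The Ceresa cycle}
\medskip

Pirola and Zucconi \cite{PZ} proved that a family on which the Ceresa cycle has torsion Abel--Jacobi image has at most $2g-1$ moduli. Theorem \ref{null} gives a bound of the same kind for every monodromy group.

\begin{thm}\label{ceresa}
Assume that the Ceresa cycle of a very general curve of the family is torsion modulo algebraic equivalence. Then $m_i\leq2\rho_i$ for all $i$, and $m\leq2(\rho_1+\dots+\rho_s)$. In particular this holds for hyperelliptic families.
\end{thm}
\begin{proof}
Work at a very general point $b$. By Pulte's theorem \cite{Pu}, twice the extension class of $\bE_b$ is the image of the Abel--Jacobi class of the Ceresa cycle based at $p$, under a natural morphism of Hodge structures. Let $L\subseteq\Hom(K,H)$ be the largest Hodge substructure of type $\{(0,-1),(-1,0)\}$. The hypothesis implies that a multiple of the extension class lies in the intermediate Jacobian of $L$.

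With $\bN$ as in the proof of \ref{rigid}(i), the extension $\bN_b/L$ therefore splits over $\Q$. So the Mumford--Tate group, and with it the monodromy group, fixes a splitting modulo $L$. It follows that $W\subseteq L$. As $L_\C$ maps $F^2K$ to $F^1H$, all holomorphic forms are null.

If $m_i>0$, then by (\ref{costs}) there is a nonzero form $y\in\g_iH_\C$ with $c(y)\leq\rho_i$, and theorem \ref{null} applies. Finally $m\leq\sum m_i$.
\end{proof}

\begin{remark}\label{last}
(i) The constants cannot be improved. For every prime $\ell>5$, Ellenberg \cite{E} constructs a family of curves of genus $(\ell-1)/2$, with three moduli and with multiplication by $\Q(\cos2\pi/\ell)$. By lemma \ref{count} it has $\sum\rho_i=1$, so equality holds in theorem \ref{main} and in corollary \ref{field}. Mestre's hyperelliptic families \cite{Me}, which have two moduli and multiplication by the same fields, give equality in theorem \ref{ceresa}. In corollary \ref{power}, the Jacobians themselves have $3n-3$ moduli.

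(ii) In the second inequality of theorem \ref{main}, the sum cannot be replaced by the maximum. Consider the $(\mathbb{Z}/2)^3$--covers of $\mathbb{P}^1$ branched at seven points, whose local monodromies are the seven nonzero elements. They have genus $7$ and four moduli. Each nontrivial character is ramified at four points, so the Jacobians are isogenous to products of elliptic curves, and $\rho=1$. We do not know whether $m\leq4\rho$ holds for all families of curves.
\end{remark}

\end{document}
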